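\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ic}{\mathbf{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\IO}{I\Omega}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\RHom}{R\mathcal{H}om}

\title{Green functions for symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

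\begin{document}

\begin{abstract}
Let $X$ be a variety with symplectic singularities. We prove that the local intersection cohomology of $X$ vanishes in odd degrees and is of Tate type in even degrees. The same holds for the closure of any symplectic leaf, with coefficients in any local system with finite monodromy, and for the fibres of any projective crepant partial resolution. No group action or symplectic resolution is assumed. We deduce this from a coherent statement: the Hodge-graded pieces of the intersection complex of $X$ are the perverse coherent intermediate extensions of the bundles $\Omega^p$, and so satisfy a Lefschetz theorem for the symplectic form. It follows that every conical symplectic singularity has Green functions, which obey the Lusztig--Shoji relations, and that its category of perverse sheaves is semisimple.
\end{abstract}

\maketitle
\setcounter{section}{-1}

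\section{Introduction}

Let $G$ be a simple algebraic group over $\C$, with nilpotent cone $\mathcal N$. The generalized Green functions of $G$ record the stalks of the intersection complexes of local systems on the orbits in $\mathcal N$. Their theory rests on the fact that these stalks vanish in odd degrees. For the local systems in the Springer correspondence this was established type by type, by Shoji \cite{Sho} and Beynon--Spaltenstein \cite{BS}, and again in \cite{DLP}. Lusztig \cite[\S24]{Lu86} proved it for all local systems, using character sheaves and the classification of cuspidal data.

Green functions are the main source of information on the singularities of orbit closures. Lusztig's conjecture \cite{Lu81} that special pieces are rationally smooth was verified in the exceptional types by computing them. Juteau, Levy, Sommers and Yu \cite{JLSY} have now proved his stronger conjecture, that each special piece is a finite quotient of a smooth variety. That variety is open in the affinization of a cover of the special orbit. They use Green functions to study such covers, and propose them as the tool for finding generic singularities of covers in the exceptional types.

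The covers, slices, finite quotients and Coulomb branches that occur in \cite{JLSY} all have symplectic singularities in the sense of Beauville \cite{Bea}. One may therefore ask whether the good behaviour of Green functions comes from the group or from the symplectic form. We show that it comes from the form.

For a local system $\cV$ on a smooth locally closed subvariety $L$, write $\IH^k_x(\overline L,\cV)$ for the stalk of $\ic(L,\cV)$ at $x$ in degree $k-\dim L$. If $\cV$ has finite monodromy, this carries a natural mixed Hodge structure.

\begin{maintheorem}
Let $X$ be a symplectic variety, $L$ a symplectic leaf of $X$, and $\cV$ a $\Q$-local system on $L$ with finite monodromy. For every $x\in\overline L$:
\begin{enumerate}
\item $\IH^k_x(\overline L,\cV)=0$ if $k$ is odd;
\item $\IH^k_x(\overline L,\cV)$ is a direct sum of copies of $\Q(-k/2)$ if $k$ is even.
\end{enumerate}
\end{maintheorem}

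The closest earlier result is due to Kaledin \cite[Theorem 2.12]{Kal}: the fibres of a symplectic resolution have only even cohomology, of type $(p,p)$. This covers the complexes that occur in the direct image from a symplectic resolution, when there is one. It does not reach the other local systems, even on $\mathcal N$. Nor does it reach singular varieties that are $\Q$-factorial and terminal. Some further families were known by special methods, such as hypertoric varieties \cite{PW}. For an isolated singularity with a hyperk\"ahler cone metric, the odd vanishing for $\ic_X$ is a theorem of Galicki and Salamon \cite{GS}. Symplectic singularities are now known to be formally conical \cite{XZG} and to carry such metrics \cite{Oda}. We use neither result.

The theorem is deduced in \S\ref{sec:proof} from a statement about coherent sheaves. Let $\dim X=2n$, and let $\IO^p_X$ be the complex which plays the role of $\Omega^p$ for intersection cohomology. We prove in Theorem \ref{thm:coherent} that
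\[
\codim\Supp\cH^q(\IO^p_X)\ge 2q+2\quad(q\ge1),
\qquad
\omega^{n-p}\colon \IO^p_X\xrightarrow{\ \sim\ }\IO_X^{2n-p}\quad(p\le n).
\]
Together with duality, the first statement says that $\IO^p_X$ is an intermediate extension in the sense of the perverse coherent sheaves of Deligne and Arinkin--Bezrukavnikov \cite{AB}. These were applied to special pieces by Achar and Sage \cite{AS}, and to symplectic singularities by Dumanski \cite{Dum}. The second statement is the symplectic hard Lefschetz property studied by Tighe, who obtained it for the intersection cohomology of primitive symplectic varieties with isolated singularities \cite{Ti1}, and locally for $1$-forms \cite{Ti2}. The idea of combining this symmetry with a vanishing theorem and Hodge symmetry goes back, in the smooth case, to Salamon \cite{Sal} and Kaledin. Our contribution is an induction in which the support condition and the Lefschetz property supply one another.

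In \S\ref{sec:fibres} we extend Kaledin's theorem to all projective crepant partial resolutions, in particular to $\Q$-factorial terminalizations. In \S\ref{sec:conical} we take $X$ conical. We show that perverse sheaves constructible along the leaves form a semisimple category, that every leaf has cohomology of Hodge--Tate type, and that the Lusztig--Shoji relations hold. In the presence of a suitable torus action, we also compute $\dim\IH^*(X)$ as a number of Lagrangian subvarieties.

All of these results concern cohomology in characteristic zero. They do not distinguish smoothness from rational smoothness, and we do not settle the problem, posed in \cite{JLSY}, of listing the generic singularities of nilpotent covers.

\vspace{0.3cm}
\noindent
{\bf Some notation and terminology}

Varieties are irreducible and defined over $\C$. A \emph{symplectic variety} is a normal variety $X$ with a symplectic form $\omega$ on $X^{\reg}$ whose pull-back extends to a regular form on a resolution. We use the letter $\omega$ for all its pull-backs. We always write $\dim X=N=2n$. Resolutions are projective, and are isomorphisms over the smooth locus unless they are composites. Intersection complexes are normalized to be perverse, and are regarded as Hodge modules \cite{Sa88,Sa90}. Thus $\ic_X$ is pure of weight $N$. Functors on constructible complexes are derived. For $A\in D^b_{\mathrm{coh}}(X)$ we put $A^\vee=\RHom(A,\cO_X)$.

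\section{Symplectic varieties and Hodge modules}

\subsection{General set-up}

Let $X$ be a symplectic variety. By normality, the Poisson bracket on $X^{\reg}$ extends to $\cO_X$. We use the following results.
\begin{enumerate}
\item[(S1)] A normal variety with a symplectic form on its smooth locus is symplectic if and only if it has rational Gorenstein singularities \cite[Theorem 6]{Nam}.
\item[(S2)] $X$ has a finite stratification by its symplectic leaves. These are smooth, connected and of even dimension, and their tangent spaces are spanned by Hamiltonian vector fields. The normalization of the closure of a leaf is a symplectic variety \cite[Theorems 2.3 and 2.5]{Kal}.
\item[(S3)] If a smooth projective variety maps into a fibre of a resolution of $X$, then $\omega$ pulls back to zero on it \cite[Lemma 2.9]{Kal}.
\end{enumerate}
The local flows of Hamiltonian vector fields preserve each leaf and act locally transitively on it. Hence the cohomology sheaves of any $\ic(L,\cV)$ are locally constant along the leaves. Let $\Sigma\subset X$ be the finite set of zero-dimensional leaves.

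\begin{lemma}\label{lem:cover}
Let $\widetilde L\to L$ be a connected finite \'etale cover of a leaf. Then the normalization $\widetilde X$ of $\overline L$ in $\widetilde L$ is a symplectic variety.
\end{lemma}

\begin{proof}
Choose a resolution of $\widetilde X$ that maps to a resolution of $\overline L$. By (S2), the form on $\widetilde L$ extends to it, so it is regular on $\widetilde X^{\reg}$. The complement of $\widetilde L$ has codimension at least $2$, because leaves have even dimension. So the form is non-degenerate on all of $\widetilde X^{\reg}$.
\end{proof}

The next lemma is a version of the Weinstein splitting theorem.

\begin{lemma}\label{lem:split}
Let $x\in X\setminus\Sigma$. There is a locally closed symplectic variety $X'\ni x$ of dimension $N-2$ with an isomorphism of analytic germs $(X,x)\cong(\C^2,0)\times(X',x)$.

Suppose also that $f\colon Y\to X$ is projective and birational, and that $Y$ is symplectic with form $f^*\omega$. Then $X'$ can be chosen so that $f'\colon Y'=f^{-1}(X')\to X'$ has the same properties, and $f$ is analytically isomorphic to $\mathrm{id}\times f'$ over a neighbourhood of $x$.
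\end{lemma}

\begin{proof}
Choose regular functions $u,v$ vanishing at $x$ with $\{u,v\}(x)\neq0$. Shrink $X$ so that $\{u,v\}$ is invertible, and let $X'$ be the subscheme $u=v=0$. Embed $X$ in an affine space, and extend $u,v$ and their Hamiltonian vector fields $\xi_u,\xi_v$ to it. By the inverse function theorem,
\[
(a,b,y)\longmapsto\exp(a\xi_u)\exp(b\xi_v)\,y
\]
identifies $\C^2\times\{u=v=0\}$ with the affine space, locally near any point of $X'$. The flows preserve the ideal of $X$, so this map identifies $\C^2\times X'$ with $X$ locally.

It follows that $X'$ is normal with rational Gorenstein singularities, and that $X'^{\reg}=X'\cap X^{\reg}$. After shrinking, $X'$ is irreducible. The restriction of $\omega$ to $X'^{\reg}$ is non-degenerate, since $\{u,v\}$ is invertible. So $X'$ is symplectic by (S1).

For the second part, apply the same argument to $f^*u$ and $f^*v$. Their Hamiltonian vector fields lift $\xi_u$ and $\xi_v$. Since $f$ is proper, their flows exist for small times on the preimage of a neighbourhood of $x$. This gives the product decomposition of $f$, from which $f'$ is birational.
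\end{proof}

\subsection{The graded de Rham complex}

Let $M$ be a polarizable Hodge module of weight $N$ on $X$. Put
\[
\Omega^p(M)=\Gr^F_{-p}\DR(M)[p-N]\in D^b_{\mathrm{coh}}(X),
\qquad
\IO^p_X=\Omega^p(\ic_X).
\]
On $X^{\reg}$, the complex $\IO_X^p$ is the bundle $\Omega^p$ in degree $0$. We use the following results of Saito \cite{Sa88,Sa90}; see \cite[\S\S4, 8]{KS} for an account.
\begin{enumerate}
\item[(H1)] $\cH^q(\Omega^p(M))=0$ for $p+q>N$. Indeed, $\DR(M)$ lies in degrees $\le0$.
\item[(H2)] $(\IO^p_X)^\vee\cong\IO^{N-p}_X$. Here we use that $\cO_X[N]$ is the dualizing complex of $X$.
\item[(H3)] The functor $\Gr^F\DR$ commutes with projective direct images. For a resolution $h\colon\widetilde X\to X$, the module $\ic_X$ is a direct summand of $h_*\Q_{\widetilde X}[N]$. The inclusion and projection give maps
\[
\IO^p_X\xrightarrow{\ \iota\ }Rh_*\Omega^p_{\widetilde X}\xrightarrow{\ \pi\ }\IO^p_X
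\]
which are the identity on $X^{\reg}$. In particular $\IO^p_X=0$ unless $0\le p\le N$.
\item[(H4)] The analytification of $\ic_X$, with its filtration, depends only on the analytic space of $X$, and is compatible with products with a manifold.
\end{enumerate}

For $x\in X$, let $i_x$ be the inclusion and put $M^k_x=H^{k-N}(i_x^*M)$. This is a mixed Hodge structure of weights $\le k$. The stalk at $x$ of the analytic de Rham complex computes $M_x^*\otimes\C$. Its filtration is exhaustive and bounded below, and all but finitely many graded pieces are acyclic. So there is a convergent spectral sequence
\begin{equation}\label{eq:ss}
E_1^{p,q}=\cH^q(\Omega^p(M))_x\otimes_{\cO_{X,x}}\cO^{\mathrm{an}}_{X,x}\ \Longrightarrow\ M^{p+q}_x\otimes\C,
\qquad d_r\colon E_r^{p,q}\to E_r^{p+r,q-r+1}.
\end{equation}
By faithful flatness, $E_1^{p,q}=0$ if and only if $\cH^q(\Omega^p(M))_x=0$.

\begin{lemma}\label{lem:tate}
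Suppose that $\cH^q(\Omega^p(M))_x=0$ whenever $q>p$. Then $M^k_x$ is zero for $k$ odd, and is a direct sum of copies of $\Q(-k/2)$ for $k$ even.
\end{lemma}

\begin{proof}
Let $G^\bullet$ be the decreasing filtration of $M^k_x\otimes\C$ given by \eqref{eq:ss}. By hypothesis $E_1^{p,k-p}=0$ for $p<k/2$. So $G^{\lceil k/2\rceil}$ is the whole space.

The adjunction $M\to i_{x*}i_x^*M$ is a morphism in the derived category of mixed Hodge modules. It therefore induces a morphism of de Rham complexes in the filtered derived category. On stalks at $x$ this is the identity of $M_x^k\otimes\C$, and the target induces the Hodge filtration $F^\bullet$. Hence $G^p\subseteq F^p$.

Thus every Hodge type $(a,b)$ of $M^k_x$ has $a\ge k/2$. By Hodge symmetry it also has $b\geq k/2$. The weights are at most $k$, so $a=b=k/2$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{General framework}

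Consider the following condition on $A\in D^b_{\mathrm{coh}}(X)$:
\begin{equation}\label{eq:star}
\codim\Supp\cH^q(A)\ge 2q+2\quad\text{for all }q\ge1. \tag{$*$}
\end{equation}
The empty set has infinite codimension. The next lemma is the uniqueness of coherent intermediate extensions \cite{AB}, in the form we need.

\begin{lemma}\label{lem:unique}
Let $X$ be normal and Gorenstein, and let $\phi\colon A\to B$ be a morphism in $D^b_{\mathrm{coh}}(X)$ which is an isomorphism on $X^{\reg}$. If $A$, $B$, $A^\vee$ and $B^\vee$ satisfy \eqref{eq:star}, then $\phi$ is an isomorphism.
\end{lemma}

\begin{proof}
Suppose that the cone $C$ of $\phi$ is non-zero. Let $\eta$ be a generic point of its support, of codimension $c$. Then $c\ge2$, so $k=\lfloor c/2\rfloor\ge1$.

Since $2k+2>c$, condition \eqref{eq:star} shows that the four complexes have no cohomology at $\eta$ in degrees $\ge k$. The triangles $A\to B\to C$ and $C^\vee\to B^\vee\to A^\vee$ then give
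\[
\cH^j(C)_\eta=0\quad(j\ge k),\qquad \cH^j(C^\vee)_\eta=0\quad(j\ge k+1).
\]
The cohomology of $C_\eta$ has finite length. By local duality, $\cH^j(C^\vee)_\eta$ is Matlis dual to $\cH^{c-j}(C)_\eta$. So $\cH^j(C)_\eta=0$ also for $j\le c-k-1$. As $c-k-1\ge k-1$, we get $C_\eta=0$, a contradiction.
\end{proof}

Now let $X$ be symplectic, and fix $h$, $\iota$, $\pi$ as in (H3). The form $\omega$ is regular on $\widetilde X$. So for $0\le p\le n$ we can define
\begin{equation}\label{eq:phi}
\phi^p\colon\ \IO^p_X\xrightarrow{\ \iota\ }Rh_*\Omega^p_{\widetilde X}
\xrightarrow{\ \omega^{n-p}\wedge\ }Rh_*\Omega^{N-p}_{\widetilde X}\xrightarrow{\ \pi\ }\IO^{N-p}_X .
\end{equation}
On $X^{\reg}$ this is the wedge product with $\omega^{n-p}$, which is an isomorphism.

\subsection{Main theorem}

\begin{theorem}\label{thm:coherent}
Let $X$ be a symplectic variety of dimension $N=2n$. Then:
\begin{enumerate}
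\item $\cH^q(\IO^p_X)=0$ for $q>p$;
\item every $\IO^p_X$ satisfies \eqref{eq:star};
\item $\phi^p\colon\IO^p_X\to\IO_X^{N-p}$ is an isomorphism for $0\le p\le n$.
\end{enumerate}
\end{theorem}

\begin{proof}
By (H2) and Lemma \ref{lem:unique}, (3) holds on any open subset where (2) holds. We prove (1) and (2) by induction on $N$. The case $N=0$ is trivial, so let $N>0$.

\smallskip
\emph{Step 1: points outside $\Sigma$.} Near such a point, Lemma \ref{lem:split} and (H4) give an analytic isomorphism
\[
\IO^p_X\cong\bigoplus_{a=0}^2\Omega^a_{\C^2}\boxtimes\IO^{p-a}_{X'} .
\]
So $\cH^q(\IO^p_X)$ is locally a direct sum of pull-backs of the sheaves $\cH^q(\IO^{p-a}_{X'})$. By induction, (1) and (2) hold on $X\setminus\Sigma$. Hence so does (3).

The remaining assertions are local. We may assume that $X$ is affine and $\Sigma=\{x\}$. Put $U=X\setminus\{x\}$.

\smallskip
\emph{Step 2: $\cH^q(\IO^p_X)=0$ for $p<q<N-p$.} Here $p<n$, and we may assume $p\ge0$. By (H2) and local duality, the local cohomology group $H^q_{\{x\}}(\IO^p_X)$ is Matlis dual to $\cH^{N-q}(\IO^{N-p}_X)_x$. This is zero by (H1), because $N-q>p$. So the left vertical arrow in the following commutative square is injective:
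\[
\begin{array}{ccc}
H^q(X,\IO^p_X)&\xrightarrow{\ \phi^p\ }&H^q(X,\IO^{N-p}_X)\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
H^q(U,\IO^p_X)&\xrightarrow{\ \phi^p\ }&H^q(U,\IO^{N-p}_X).
\end{array}
\]
The bottom arrow is an isomorphism by Step 1. The top right group is zero by (H1), since $X$ is affine and $q>p$. Hence $H^q(X,\IO^p_X)=0$. As $X$ is affine, this proves the claim.

\smallskip
\emph{Step 3: $\cH^{N-p}(\IO^p_X)_x=0$ for $p\le n$.} We use the spectral sequence \eqref{eq:ss} for $M=\ic_X$, in the spirit of van Straten and Steenbrink \cite{SvS}. By (H1), all terms of total degree greater than $N$ vanish. So no non-zero differential leaves the position $(p,N-p)$.

A differential arriving there starts at a position $(p',q')$ with $p'\le p-1\le n-1$ and $q'=N-p'-1$. Then $p'<q'<N-p'$, so $E_1^{p',q'}=0$ by Step 2.

Therefore $E_1^{p,N-p}=E_\infty^{p,N-p}$. This is a subquotient of $\cH^0(\ic_X)_x\otimes\C$, which is zero by the support condition for $\ic_X$.

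\smallskip
\emph{Step 4: conclusion.} For $p<n$, Steps 2 and 3 and (H1) give $\cH^q(\IO_X^p)_x=0$ for all $q>p$. For $p=n$, Step 3 and (H1) give the vanishing for all $q\ge n$. For $p>n$, (H1) gives it for $q>N-p$, and $N-p<n$. This proves (1).

In all three cases $\cH^q(\IO^p_X)_x=0$ for $q\ge n$. For $1\le q\le n-1$, the point $x$ has codimension $2n\ge2q+2$. Together with Step 1, this proves (2).
\end{proof}

We can now prove the theorem stated in the introduction.

\begin{proof}[Proof of the main theorem]
For $\ic_X$ itself, combine Theorem \ref{thm:coherent}(1) with Lemma \ref{lem:tate}.

In general, choose a connected finite \'etale cover $\widetilde L\to L$ that trivializes $\cV$. Let $\nu\colon\widetilde X\to\overline L$ be the finite morphism from Lemma \ref{lem:cover}. Then $\ic(L,\cV)$ is a direct summand of a sum of copies of $\nu_*\ic_{\widetilde X}$, as a Hodge module. The stalk of $\nu_*\ic_{\widetilde X}$ at $x$ is the sum of the stalks of $\ic_{\widetilde X}$ at the points of $\nu^{-1}(x)$. Since $\widetilde X$ is symplectic, the first case applies to these.
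\end{proof}

A complex local system with finite monodromy is a summand of the complexification of a rational one. So the odd vanishing holds with complex coefficients too.

\section{Fibres of crepant partial resolutions}\label{sec:fibres}

Every symplectic variety has a $\Q$-factorial terminalization, and its fibres take the place of Springer fibres. The following theorem applies to them. For $Y$ smooth it is Kaledin's theorem.

\begin{theorem}\label{thm:fibres}
Let $f\colon Y\to X$ be a projective birational morphism of symplectic varieties with $\omega_Y=f^*\omega_X$. Then $f_*\ic_Y$ is perverse. For every $x\in X$, the group $H^k(f^{-1}(x),\ic_Y[-N])$ is zero for $k$ odd, and is a direct sum of copies of $\Q(-k/2)$ for $k$ even.
\end{theorem}

\begin{proof}
By the decomposition theorem, $f_*\ic_Y\cong\bigoplus_jM_j[-j]$ with $M_j$ pure of weight $N+j$. We first show that $M_j=0$ for $j\ne0$, by induction on $N$. By Verdier duality it is enough to treat $j>0$.

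By Lemma \ref{lem:split} and induction, $M_j$ is supported on $\Sigma$. Suppose that its summand at $x\in\Sigma$ is a non-zero Hodge structure $H$. The weight of $H$ is $N+j>2n$. So by Hodge symmetry $\Gr_F^pH\ne0$ for some $p>n$. Put $q=N+j-p$.

By (H3), $\Gr^p_FH$ is a direct summand of $(R^qf_*\IO^p_Y)_x$; in particular $p\le N$. Let $\widetilde Y\to Y$ be the resolution used to define $\phi^{N-p}$ on $Y$, and let $h\colon\widetilde Y\to X$ be the composite. Since $\phi^{N-p}$ is an isomorphism, the composite
\begin{equation}\label{eq:onto}
(R^qh_*\Omega^{N-p}_{\widetilde Y})_x\xrightarrow{\ \omega^{p-n}\wedge\ }(R^qh_*\Omega^p_{\widetilde Y})_x\xrightarrow{\ r\ }\Gr^p_FH
\end{equation}
is surjective. Here $r$ is induced by the projection $h_*\Q_{\widetilde Y}[N]\to f_*\ic_Y\to i_{x*}H[-j]$.

Put $Z=h^{-1}(x)$, and let $\widetilde Z$ be the disjoint union of resolutions of its components. By adjunction, the projection factors through $i_{x*}i_x^*h_*\Q_{\widetilde Y}[N]$. So $r$ factors through the map on $\Gr_F^p$ given by a morphism of mixed Hodge structures $H^{N+j}(Z)\to H$. This morphism kills $W_{N+j-1}$, which is the kernel of $H^{N+j}(Z)\to H^{N+j}(\widetilde Z)$ by \cite[8.2.5]{Del}. Hence $r$ kills every class whose pull-back to $H^q(\widetilde Z,\Omega^p)$ is zero.

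By (S3), $\omega$ vanishes on $\widetilde Z$. As $p>n$, the composite \eqref{eq:onto} is zero. This is a contradiction.

Thus $M=f_*\ic_Y$ is a Hodge module of weight $N$, and $\Omega^p(M)=Rf_*\IO^p_Y$. For $p\le n$, Theorem \ref{thm:coherent}(3) gives $\Omega^p(M)\cong\Omega^{N-p}(M)$, which lies in degrees $\le p$ by (H1). For $p>n$, (H1) gives the same bound directly. Now apply Lemma \ref{lem:tate}.
\end{proof}

\section{Green functions of a conical symplectic singularity}\label{sec:conical}

In this section $X$ is \emph{conical}: it is affine, with a $\C^\times$-action that contracts it to a point $o$ and gives $\omega$ positive weight.

Every leaf $L$ has finite fundamental group. Indeed, the normalization of $\overline L$ is again conical, and its smooth locus has finite fundamental group by \cite{Brn}. The complement of $L$ in that smooth locus has codimension at least $2$. So the main theorem applies to every local system on every leaf.

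Let $I$ be the finite set of pairs $i=(L_i,\cV_i)$, where $L_i$ is a leaf and $\cV_i$ is an irreducible $\Q$-local system on it. Put $\ic_i=\ic(L_i,\cV_i)$. Each $\cV_i$ is self-dual, so each $\ic_i$ is self-dual up to a Tate twist.

\subsection{Orthogonality relations}

Call a mixed Hodge structure \emph{Hodge--Tate} if all its types are of the form $(p,p)$.

\begin{proposition}\label{prop:conical}
\begin{enumerate}
\item The category of perverse sheaves on $X$ that are constructible along the leaves is semisimple.
\item For every leaf $L$ and every $\Q$-local system $\cV$ on $L$, the groups $H^k_c(L,\cV)$ are Hodge--Tate.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The simple objects are the $\ic_i$, so we must show that $\Hom(\ic_i,\ic_{i'}[1])=0$. By d\'evissage it is enough to show that $H^1(L,K)=0$ for each leaf $j\colon L\to X$, where
\[
K=\RHom(j^*\ic_i,\,j^!\ic_{i'}).
\]
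By the main theorem, $j^*\ic_i$ lies in even degrees $\le-\dim L$. By duality, $j^!\ic_{i'}$ lies in even degrees $\ge-\dim L$. So the cohomology sheaves of $K$ are local systems in even degrees $\ge0$. Hence $H^1(L,K)=H^1(L,\cH^0K)$, which is zero because $\pi_1(L)$ is finite.

(2) We use induction on $\dim L$. Since the action contracts $X$ to $o$, the cohomology $H^*(X,\ic(L,\cV))$ is the stalk at $o$ (see \cite{Spr}). It is Hodge--Tate by the main theorem. By duality, so is $H_c^*(X,\ic(L,\cV))$.

Let $L'$ be a leaf in the boundary of $L$. By the main theorem, the cohomology sheaves of $\ic(L,\cV)|_{L'}$ are Tate twists of local systems with trivial Hodge structure. By induction, their compactly supported cohomology is Hodge--Tate. The long exact sequences of the stratification now give the result for $L$.
\end{proof}

For $i,j\in I$, define the \emph{Green function}
\[
P_{ij}(q)=\sum_k\,\bigl[\,\cH^{2k-\dim L_i}(\ic_i)|_{L_j}:\cV_j\,\bigr]\,q^k\ \in\ \mathbb N[q].
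\]
For a Hodge--Tate graded space $H^*$, put $E(H^*)=\sum_{k,m}(-1)^k\dim(\Gr^W_{2m}H^k)\,q^m$. Define
\[
\Lambda_{jj'}=\begin{cases}E\bigl(H^*_c(L_j,\cV_j\otimes\cV_{j'})\bigr)&\text{if }L_j=L_{j'},\\0&\text{otherwise,}\end{cases}
\qquad
\Theta_{ii'}=E\bigl(H^*_c(X,\ic_i\otimes\ic_{i'})\bigr).
\]
These are defined, by Proposition \ref{prop:conical}(2) and the main theorem. Order the leaves compatibly with closure, and divide the matrices into blocks by leaves.

\begin{corollary}[Lusztig--Shoji relations]\label{cor:LS}
We have $\Theta=P\Lambda P^{t}$. The matrix $\Theta$ determines $P$ and $\Lambda$, as the unique solution with $P$ block unitriangular and $\Lambda$ block diagonal.
\end{corollary}

\begin{proof}
By the main theorem, the class of $\ic_i|_{L_j}$ is the sum of the classes $P_{ij'}(q)\,[\cV_{j'}]$ over all $j'$ with $L_{j'}=L_j$, where $q$ stands for $\Q(-1)$. No signs occur, since all degrees are even. The identity follows from the additivity of $E$ over the leaves.

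In the block of $\Lambda$ attached to $L$, the highest power of $q$ is $q^{\dim L}$. Its coefficient is the diagonal matrix $(\dim\Hom(\cV_j,\cV_{j'}))$, which is invertible. So every block of $\Lambda$ is invertible over $\Q(q)$, and such a block factorization is unique.
\end{proof}

\subsection{Attracting sets}

Suppose that a second $\C^\times$-action on $X$ preserves $\omega$ and has $o$ as its only fixed point. Let $X^+$ and $X^-$ be the closed subsets of points that tend to $o$ as $t\to0$ and as $t\to\infty$. The dimension estimate below is the one familiar from Mirkovi\'c and Vilonen \cite{MV}. The main theorem turns the resulting Euler characteristic into a dimension.

\begin{proposition}\label{prop:attract}
The total dimension of $\IH^*(X)=\IH^*_o(X)$ is the number of $n$-dimensional irreducible components of $X^+\cap X^{\reg}$.
\end{proposition}

\begin{proof}
We first show that $\dim(X^\pm\cap L)\le\frac12\dim L$ for each leaf $L$. Take an equivariant resolution of the normalization of $\overline L$. By properness, $X^+\cap L$ is covered by the attracting sets $A$ of the fixed components $Z$ lying over $o$. Each $Z$ is smooth and projective, and each $A$ is smooth. Since $\omega$ is invariant, letting $t\to0$ shows that $\omega|_A$ is pulled back from $Z$. It is therefore zero by (S3). So $A\cap L$ is isotropic. The same argument applies to $X^-$.

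On a leaf $L\ne X^{\reg}$, the complex $\ic_X$ lies in degrees $\le-\dim L-2$, by the support condition and the main theorem. It follows that $H^k_c(X^\pm,\ic_X)=0$ for $k>0$, and that
\[
H^0_c(X^+,\ic_X)=H_c^{2n}(X^+\cap X^{\reg},\Q).
\]
By Braden's theorem \cite{Bra}, $H^k_c(X^+,\ic_X)$ is dual to $H_c^{-k}(X^-,\ic_X)$. So it also vanishes for $k<0$.

The number of components is therefore $\chi_c(X^+,\ic_X)$. The action has no fixed points on $X^+\setminus\{o\}$, so this is the Euler characteristic of the stalk at $o$. By the main theorem, that is $\dim\IH^*_o(X)$.
\end{proof}

In particular, $\ic_X$ has a one-dimensional stalk at $o$ if and only if there is exactly one such component.

\section{Further related examples}

\begin{example}
a) The nilpotent cone is a conical symplectic variety whose leaves are the nilpotent orbits. So the main theorem recovers, over $\C$, the odd vanishing for all generalized Green functions. The proof uses no character sheaves, no classification and no Springer resolution.

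Theorem \ref{thm:coherent} applies to the affinization $\widetilde X$ of every cover of every nilpotent orbit, including the covers used in \cite{JLSY}. It identifies each $\IO^p_{\widetilde X}$ with the coherent intermediate extension of $\Omega^p$ from the smooth locus.

b) Coulomb branches are symplectic varieties \cite{Bel}, and so is the affine closure of $T^*(G/U)$ for a maximal unipotent subgroup $U$ \cite{Gan}. The main theorem and Theorem \ref{thm:fibres} apply to all of them. The results of \S\ref{sec:conical} apply whenever they are conical.

c) Let $X$ be a projective symplectic variety, with arbitrary singularities. Then $H^q(X,\IO^p_X)$ is the $(p,q)$-part of $\IH^{p+q}(X,\C)$. So Theorem \ref{thm:coherent}(3) gives isomorphisms
\[
\IH^{p,q}(X)\cong\IH^{2n-p,q}(X).
\]

d) The hypotheses of the main theorem cannot simply be dropped. The cone over a smooth cubic threefold has even dimension and rational Gorenstein singularities, but $\IH^3$ at its vertex has dimension $10$. With coefficients in $\mathbb F_2$, the symplectic surface $\C^2/\{\pm1\}$ has $\IH^1\ne0$ at the origin.
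\end{example}

\begin{thebibliography}{JLSY}

\bibitem[AS]{AS} P. Achar and D. Sage, \emph{Perverse coherent sheaves and the geometry of special pieces in the unipotent variety}, Adv. Math. 220 (2009).

\bibitem[AB]{AB} D. Arinkin and R. Bezrukavnikov, \emph{Perverse coherent sheaves}, Mosc. Math. J. 10 (2010).

\bibitem[Bea]{Bea} A. Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000).

\bibitem[Bel]{Bel} G. Bellamy, \emph{Coulomb branches have symplectic singularities}, Lett. Math. Phys. 113 (2023).

\bibitem[BS]{BS} W. M. Beynon and N. Spaltenstein, \emph{Green functions of finite Chevalley groups of type $E_n$ $(n=6,7,8)$}, J. Algebra 88 (1984).

\bibitem[Bra]{Bra} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[Brn]{Brn} L. Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. 226 (2021).

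\bibitem[DLP]{DLP} C. De Concini, G. Lusztig and C. Procesi, \emph{Homology of the zero-set of a nilpotent vector field on a flag manifold}, J. Amer. Math. Soc. 1 (1988).

\bibitem[Del]{Del} P. Deligne, \emph{Th\'eorie de Hodge, III}, Publ. Math. IH\'ES 44 (1974).

\bibitem[Dum]{Dum} I. Dumanski, \emph{Perverse coherent sheaves on symplectic singularities}, preprint, 2025.

\bibitem[GS]{GS} K. Galicki and S. Salamon, \emph{Betti numbers of 3-Sasakian manifolds}, Geom. Dedicata 63 (1996).

\bibitem[Gan]{Gan} T. Gannon, \emph{Proof of the Ginzburg--Kazhdan conjecture}, Adv. Math. 448 (2024).

\bibitem[JLSY]{JLSY} D. Juteau, P. Levy, E. Sommers and S. Yu, \emph{Lusztig's special pieces conjecture}, arXiv:2607.15406.

\bibitem[Kal]{Kal} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem[KS]{KS} S. Kebekus and C. Schnell, \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. 34 (2021).

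\bibitem[Lu1]{Lu81} G. Lusztig, \emph{Green polynomials and singularities of unipotent classes}, Adv. Math. 42 (1981).

\bibitem[Lu2]{Lu86} G. Lusztig, \emph{Character sheaves, V}, Adv. Math. 61 (1986).

\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem[Nam]{Nam} Y. Namikawa, \emph{Extension of 2-forms and symplectic varieties}, J. Reine Angew. Math. 539 (2001).

\bibitem[Oda]{Oda} Y. Odaka, \emph{Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.

\bibitem[PW]{PW} N. Proudfoot and B. Webster, \emph{Intersection cohomology of hypertoric varieties}, J. Algebraic Geom. 16 (2007).

\bibitem[Sa1]{Sa88} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).

\bibitem[Sa2]{Sa90} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).

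\bibitem[Sal]{Sal} S. Salamon, \emph{Quaternionic K\"ahler manifolds}, Invent. Math. 67 (1982).

\bibitem[Sho]{Sho} T. Shoji, \emph{On the Green polynomials of a Chevalley group of type $F_4$}, Comm. Algebra 10 (1982); \emph{On the Green polynomials of classical groups}, Invent. Math. 74 (1983).

\bibitem[Spr]{Spr} T. A. Springer, \emph{A purity result for fixed point varieties in flag manifolds}, J. Fac. Sci. Univ. Tokyo 31 (1984).

\bibitem[SvS]{SvS} D. van Straten and J. Steenbrink, \emph{Extendability of holomorphic differential forms near isolated hypersurface singularities}, Abh. Math. Sem. Univ. Hamburg 55 (1985).

\bibitem[Ti1]{Ti1} B. Tighe, \emph{The LLV algebra for primitive symplectic varieties with isolated singularities}, preprint, 2022.

\bibitem[Ti2]{Ti2} B. Tighe, preprint on the Du Bois complex and the intersection Hodge module of a symplectic variety, 2024.

\bibitem[XZG]{XZG} C. Xu, Z. Zhuang and H. Guenancia, \emph{Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, arXiv:2606.02401.

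\end{thebibliography}

\end{document}
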